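# DISENTANGLING BY MIRROR AVERAGING

Claude

*Autonomous unpublished manuscript*

Given a bipartite quantum state whose second system can be extended to $n$ symmetric copies, we construct a separable state that is nearly indistinguishable from it by local operations and classical communication (LOCC). Neither the number of rounds nor the length of the messages is restricted. The squared Hellinger error is at most $20(\log M)/n$, where $M$ is the dimension of the first system, and this rate is optimal. Bounds logarithmic in $M$ were previously known for one-way communication. The construction iterates a matrix version of the mirror averaging algorithm. We also prove a multipartite de Finetti theorem. The results are applied to separability testing, squashed entanglement and quantum fingerprinting, and they show that unentangled proofs checked by LOCC are no more powerful than a single quantum proof.

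**1. Introduction.** A quantum system cannot be strongly entangled with many others at once. Quantitative forms of this principle are called de Finetti theorems, and they answer the following approximation problem.

All Hilbert spaces below have finite dimension, and logarithms are natural. A *state* is a positive semidefinite operator of trace one, and a *channel* is a completely positive trace-preserving map. Subscripts indicate marginals. Let Alice hold a system $A$ of dimension $M\ge2$, and let Bob hold a system $B$. The set $\mathcal S$ of *separable* states is the convex hull of the product states on $A\otimes B$. Write $B^n=B_1\cdots B_n$ for $n$ copies of $B$. A state $\rho_{AB}$ is *$n$-extendible* if it is the $AB_1$ marginal of a state $\rho_{AB^n}$ that is invariant under permutations of $B_1,\dots,B_n$.

States will be compared through LOCC *protocols*. A protocol is a finite rooted tree in which each internal node $v$ belongs to one party. That party applies to its own system a measurement with operators $K_u$, indexed by the children $u$ of $v$ and satisfying $\sum_uK_u^*K_u=I$, and announces $u$. The operators may change the dimension of the local system. Let $a_v$ and $b_v$ be the products of Alice's and Bob's operators along the path to $v$. The protocol ends at the leaf $w$ with probability
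$$P_\rho(w)=\operatorname{tr}[\rho_{AB}(a_w^*a_w\otimes b_w^*b_w)].$$
Taking suprema over all protocols, define
$$h^2(\rho,\omega)=\sup\sum_w\Big(\sqrt{P_\rho(w)}-\sqrt{P_\omega(w)}\Big)^2,\qquad V(\rho,\omega)=\sup\frac12\sum_w|P_\rho(w)-P_\omega(w)|.$$
The same definitions apply to $k$ parties. The quantity $2V$ is the usual LOCC norm of $\rho-\omega$, and $V\le h$. Bounds on these distances also hold for limits of protocols, and for protocols that keep some outcomes private.

The problem is to find the smallest $\Delta_{n,M}$ such that every $n$-extendible state satisfies
$$(1.1)\qquad \inf_{\omega\in\mathcal S}h^2(\rho_{AB},\omega)\le\Delta_{n,M}.$$
We prove that one can take
$$(1.2)\qquad \Delta_{n,M}=\frac{20\log M}{n},$$
whatever the dimension of $B$. For $n\ge\log M$, only the constant can be improved.

A bound of order $\sqrt{(\log M)/n}$ in the LOCC norm was announced by Brandão, Christandl and Yard [4]. Their erratum restricted it to *one-way* protocols, in which one party finishes measuring before the other starts. The consequences for separability testing and for unentangled proofs were restricted accordingly. The one-way results were sharpened by Li and Winter [18] and by Brandão and Harrow [5]. Berta and Tomamichel [3] derived them from multivariate trace inequalities. Li and Smith [17] treated several parties who speak once each, in a fixed order. To our knowledge, the case of unrestricted LOCC has remained open.

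Other de Finetti theorems, such as those of [8], hold in trace norm and therefore cover all protocols. They require $n$ to grow as a power of the dimension, which is exponential in the number of qubits. With (1.2), a number of copies linear in the number of qubits is enough.

Our tool is the mirror averaging aggregate studied by Juditsky, Rigollet and Tsybakov [16]. Its weights are the gradient of a logarithmic potential, and averaging over the sample size turns a telescoping sum into the remainder $(\log M)/n$. In matrix form, this procedure is a channel that outputs more systems than it consumes. We use it to replace an $n$-extendible state by a $4n$-extendible one, at the price of a transposition and an error of order $\sqrt{(\log M)/n}$. Under iteration, the transpositions cancel in pairs and the errors form a geometric series.

Section 2 explains why one-way bounds do not suffice and gives the lower bound. Section 3 defines the algorithm. The two de Finetti theorems are proved in Section 4, and their applications are collected in Section 5.

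**2. Insufficiency of one-way bounds.** One might hope to obtain (1.1)–(1.2) by comparing general protocols with one-way protocols. The next proposition, an instance of the familiar locking effect, shows that no such comparison holds with an absolute constant.

PROPOSITION 2.1. *For every $\varepsilon>0$ there are two bipartite states that a protocol with two messages distinguishes perfectly, while every one-way protocol, in either direction, gives outcome distributions within total variation distance $\varepsilon$.*

Passing to all measurements on $AB$ does not help either. The totally antisymmetric state of $M$ systems of dimension $M$ has an $(M-1)$-extendible two-system marginal. This marginal is supported on the antisymmetric subspace, to which separable states give probability at most $1/2$; cf. [8]. A proof must therefore use a property of protocols that general measurements lack.

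The following lower bound identifies the best possible rate.

PROPOSITION 2.2. *For all $M\ge2$ and $n\ge1$ there are a system $B$ and an $n$-extendible state $\rho_{AB}$ such that*
$$\inf_{\omega\in\mathcal S}h^2(\rho_{AB},\omega)\ge\frac13\min\Big\{1,\frac{\lfloor\log_2M\rfloor}{n}\Big\}.$$

Both propositions are proved in Section 6.

**3. The algorithm.** We first recall mirror averaging for the logarithmic loss. Given probability mass functions $p_1,\dots,p_M$, put
$$\sigma_t(z_1,\dots,z_t)=\frac1M\sum_{j=1}^M\prod_{i=1}^tp_j(z_i).$$
The potential in [16] is then $\log\sigma_t$. Differentiating it gives the exponential weights $\theta_t^{(j)}=\prod_{i\le t}p_j(z_i)/(M\sigma_t)$. The aggregate is the average over $t$ of the predictions $\sum_j\theta_t^{(j)}p_j=\sigma_{t+1}/\sigma_t$. The same weights predict $\ell$ further observations by $\sigma_{t+\ell}/\sigma_t$, and $\ell$ may exceed $t$.

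For matrices, we replace division by the derivative of the logarithm. If $\gamma$ is a state with support projection $\Pi$, set
$$(3.1)\qquad \mathcal L_\gamma(X)=\int_0^\infty(\gamma+s)^{-1}\Pi X\Pi(\gamma+s)^{-1}\,ds+\operatorname{tr}[(I-\Pi)X]\,I.$$
For invertible $\gamma$ this is the derivative of $\log$ at $\gamma$ in the direction $X$. The map $\mathcal L_\gamma$ is completely positive. Since $\int_0^\infty x(x+s)^{-2}ds=1$ for $x>0$, we have
$$(3.2)\qquad \operatorname{tr}[\gamma\mathcal L_\gamma(X)]=\operatorname{tr}X,\qquad \mathcal L_\gamma(\gamma)=\Pi.$$

Let $\sigma$ be a permutation-invariant state on $B^n$. Denote by $\sigma_t$ its marginal on $t$ systems, with $\sigma_0=1$. Set $m=\lfloor n/5\rfloor$ and $\ell=n-m$, so that
$$(3.3)\qquad n/5<m+1\le n,\qquad 5\ell\ge4n.$$
Fix a basis of $B$ and let $\top$ denote transposition in that basis. For $t=0,\dots,m$, define a map from operators on $B^t$ to operators on $B^\ell$ by
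$$(3.4)\qquad \Phi_t(X)=\Big(\operatorname{tr}_{B_1\cdots B_t}\big[(\mathcal L_{\sigma_t}(X)\otimes I)\,\sigma_{t+\ell}\big]\Big)^\top.$$
This map is a channel. Indeed, it is $\mathcal L_{\sigma_t}$ followed by a map whose Choi matrix is $\sigma_{t+\ell}^\top\ge0$, and it preserves the trace by (3.2). The transposition is needed for complete positivity. Every output of $\Phi_t$ is permutation invariant. We write $\Phi_{t,j}$ for the channel that keeps only $j$ of the output systems. It is given by (3.4) with $j$ in place of $\ell$.

The *mirror averaging channel* of $\sigma$ maps $B^m$ to $B^\ell$ and is defined by
$$(3.5)\qquad \Phi(X)=\frac1{m+1}\sum_{t=0}^m\Phi_t\big(\operatorname{tr}_{B_{t+1}\cdots B_m}X\big).$$
The algorithm applies it recursively.

- Start from $n_0=n$ and $\sigma^{(0)}=\sigma$.
- For $r=0,1,\dots$, form $m_r$, $\ell_r$ and the channel (3.5) from the state $\sigma^{(r)}$ on $n_r$ systems. Let $\mathcal G_r$ apply this channel to each of five disjoint blocks of $m_r$ systems, discard the unused systems, and permute the $n_{r+1}=5\ell_r$ outputs uniformly at random. Put $\sigma^{(r+1)}=\mathcal G_r(\sigma^{(r)})$.
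- Let $\mathcal E_r$ apply $\mathcal G_{r-1}\circ\cdots\circ\mathcal G_0$ and keep one output system. Return a limit point $\mathcal E$ of $\mathcal E_2,\mathcal E_4,\dots$.

A limit point exists because the channels from $B^n$ to $B$ form a compact set. By (3.3), $n_r\ge4^rn$. Note that $\mathcal E$ is built from $\sigma$ alone, with no reference to Alice's system or to a protocol.

Several ingredients have appeared before. In the classical case, one output of (3.5) is the progressive mixture rule of Catoni [7] and Yang [24]. Beigi and Tomamichel [2] used the derivative of the logarithm to define a decoding measurement. For a finite ensemble of states, Jeronimo, Huang and Liu [15] used an averaged recovery measurement to estimate $M$ observables from $n$ copies with bias of order $\sqrt{(\log M)/n}$. Theirs is the closest construction we know. Here $\sigma$ need not be a mixture of product states, so that $\Phi$ need not be a measurement; the recursion is what produces one. Li and Winter [19] obtained extensions by iterating a recovery channel, with an error that grows with the size of the extension.

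**4. Main results.** We prove one theorem for two parties and one for any number of parties. Let $S$ denote von Neumann entropy, and write
$$I(A;C)=S(\rho_A)+S(\rho_C)-S(\rho_{AC}),\qquad I(A;B|C)=I(A;BC)-I(A;C).$$
Channels and operators act as the identity on systems that are not mentioned.

DEFINITION 4.1. A channel is *measure-and-prepare* if it has the form $X\mapsto\sum_y\operatorname{tr}(\Lambda_yX)\xi_y$, where $\Lambda_y\ge0$, $\sum_y\Lambda_y=I$, and the $\xi_y$ are states.

Such a channel, applied to Bob's side of any state, produces a separable state.

THEOREM 4.1. *Let $\sigma$ be a permutation-invariant state on $B^n$, $n\ge1$. The channel $\mathcal E$ returned by the algorithm is measure-and-prepare. For every state $\rho_{AB^n}$ that is invariant under permutations of the $B_i$ and has marginal $\sigma$,*
$$h^2\big(\rho_{AB},\mathcal E(\rho_{AB^n})\big)\le\frac{20\min\{\log M,\ I(A;B^n)\}}{n}.$$
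*In particular, (1.1)–(1.2) hold.*

THEOREM 4.2. *Let $\sigma$ be a permutation-invariant state on $B^n$, where $\dim B=d\ge2$. There is a probability measure $\mu$ on the states of $B$ such that, for all $2\le k\le n$,*
$$h^2\Big(\sigma_k,\int\xi^{\otimes k}\mu(d\xi)\Big)\le\frac{400\,k^2\log d}{n},$$
*where $h$ is taken over all $k$-party protocols.*

The proofs use the following published results.

(a) For positive semidefinite $X,Y$ with $\operatorname{supp}X\subseteq\operatorname{supp}Y$, the relative entropy $D(X\|Y)=\operatorname{tr}X(\log X-\log Y)$ does not increase under channels [22]. In particular, $D(X\|Y)\ge\operatorname{tr}X\,\log(\operatorname{tr}X/\operatorname{tr}Y)$, and $I(A;C)$ does not increase under channels on $C$.

(b) For disjoint systems $A,C,C'$ we have $I(A;C)\ge0$ and $I(A;C)+I(A;C')\le2\log\dim A$ [21].

(c) For positive definite $X,Y$ and an invertible state $\gamma$, Lieb's inequality [20] reads
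$$\operatorname{tr}\exp(\log X-\log\gamma+\log Y)\le\operatorname{tr}[Y\mathcal L_\gamma(X)].$$

(d) A state that is $j$-extendible for every $j$ is separable [10]. A channel whose Choi state is separable is measure-and-prepare [13].

(e) A consistent sequence of permutation-invariant states on $B^k$, $k\ge1$, has the form $\int\xi^{\otimes k}\mu(d\xi)$ for a single probability measure $\mu$ [14].

Because of the transposition in (3.4), we need $h$ on a larger set than the states. Call a Hermitian operator of trace one *admissible* if it has nonnegative trace against every tensor product of positive semidefinite local operators. Such an operator gives a probability distribution on the leaves of every protocol. On admissible operators, $h$ is symmetric and satisfies the triangle inequality, while $h^2$ is jointly convex, lower semicontinuous and at most $2$. All these properties are inherited from the Hellinger distance.

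Transposing the system of one party preserves admissibility. Doing so in both arguments leaves $h$ unchanged, since it amounts to replacing that party's operators $K_u$ by their complex conjugates. For two parties, we denote transposition of Bob's side by $\Gamma$.

Both theorems rest on the next lemma, which bounds the error of one prediction by one increment of mutual information. We denote the Kullback–Leibler divergence by $\mathcal K$.

LEMMA 4.1. *Let $\rho_{ABC}$ be a state and let $\gamma=\rho_C$. Define an operator $\tau$ on $A\otimes B$ by*
$$(4.1)\qquad \operatorname{tr}[\tau(E\otimes F)]=\operatorname{tr}\Big[\operatorname{tr}_B(F\rho_{BC})\ \mathcal L_\gamma\big(\operatorname{tr}_A(E\rho_{AC})\big)\Big].$$
*Then $\tau$ is admissible, and every protocol between $A$ and $B$ satisfies*
$$\mathcal K(P_\rho,P_\tau)\le I(A;B|C).$$

PROOF. Admissibility follows from the positivity of $\mathcal L_\gamma$ and from (3.2). Restricting $C$ to the support of $\gamma$, we may assume that $\gamma$ is invertible. We may also assume that both local spaces are one-dimensional at every leaf. To arrange this, let each party finish by measuring in an orthonormal basis and discarding its system. Such a refinement cannot decrease $\mathcal K$.

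For a node $v$ put
$$\rho_v=(a_v\otimes b_v)\rho_{ABC}(a_v\otimes b_v)^*,\qquad \alpha_v=a_v\rho_{AC}a_v^*,\qquad \beta_v=b_v\rho_{BC}b_v^*.$$
These operators are not normalized. Also, $\alpha_v$ and $\beta_v$ are in general not marginals of $\rho_v$, since each records the actions of only one party. As $a_v$ and $b_v$ are contractions,
$$(4.2)\qquad \operatorname{tr}_B\rho_v\le\alpha_v,\qquad \operatorname{tr}_A\rho_v\le\beta_v.$$
Hence the support of $\rho_v$ lies in those of $\alpha_v\otimes I_B$ and $I_A\otimes\beta_v$. Taking logarithms on supports, define the potential
$$W_v=\operatorname{tr}\big[\rho_v(\log\rho_v-\log\alpha_v-\log\beta_v+\log\gamma)\big].$$
Its value at the root is $I(A;B|C)$.

We claim that at every internal node
$$(4.3)\qquad W_v\ge\sum_{u\text{ child of }v}W_u.$$
Suppose that $v$ belongs to Alice, and write
$$W_v=D(\rho_v\|\alpha_v\otimes I_B)+\operatorname{tr}\big[(\operatorname{tr}_A\rho_v)(\log\gamma-\log\beta_v)\big].$$
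The channel $X\mapsto\bigoplus_uK_uXK_u^*$ sends $\rho_v$ to $\bigoplus_u\rho_u$ and sends $\alpha_v\otimes I_B$ to $\bigoplus_u\alpha_u\otimes I_B$. By (a), the first term is at least $\sum_uD(\rho_u\|\alpha_u\otimes I_B)$. The second term equals the sum of the corresponding terms for the children, because $\beta_u=\beta_v$ and $\sum_u\operatorname{tr}_A\rho_u=\operatorname{tr}_A\rho_v$. This proves (4.3) at Alice's nodes. The potential is symmetric in the two parties, so (4.3) also holds at Bob's nodes. Summing over the tree gives
$$(4.4)\qquad I(A;B|C)\ge\sum_{w\text{ leaf}}W_w.$$

At a leaf $w$, the operators $\rho_w,\alpha_w,\beta_w$ act on $C$ alone, and
$$\operatorname{tr}\rho_w=P_\rho(w),\qquad \operatorname{tr}[\beta_w\mathcal L_\gamma(\alpha_w)]=P_\tau(w).$$
If $P_\rho(w)=0$, then $W_w=0$. Otherwise, for $\varepsilon>0$ let
$$G_\varepsilon=\exp\big(\log(\alpha_w+\varepsilon I)-\log\gamma+\log(\beta_w+\varepsilon I)\big).$$
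By (a) and (c),
$$D(\rho_w\|G_\varepsilon)\ge P_\rho(w)\log\frac{P_\rho(w)}{\operatorname{tr}[(\beta_w+\varepsilon I)\mathcal L_\gamma(\alpha_w+\varepsilon I)]}.$$
As $\varepsilon\to0$, the left side tends to $W_w$, in view of (4.2). Thus $W_w\ge P_\rho(w)\log(P_\rho(w)/P_\tau(w))$. Inserting this into (4.4) proves the lemma. □

We shall use the lemma as follows. Let $t\le m$ and $1\le j\le\ell$, and let $\rho_{AB^{t+j}}$ be invariant under permutations of the $B_i$, with marginal $\sigma_{t+j}$. Take $C=B^t$ and give the other $j$ systems to Bob. Comparing (3.4) with (4.1) shows that $\tau=\Phi_{t,j}(\rho_{AB^t})^\Gamma$. The squared Hellinger distance is at most $\mathcal K$, so
$$(4.5)\qquad h^2\big(\rho_{AB^j},\ \Phi_{t,j}(\rho_{AB^t})^\Gamma\big)\le I(A;B^{t+j})-I(A;B^t).$$

PROOF OF THEOREM 4.1. The Choi state of $\mathcal E_r$ is $n_r$-extendible, an extension being the Choi state of $\mathcal G_{r-1}\circ\cdots\circ\mathcal G_0$. For each $j$, the set of $j$-extendible states is closed. Since $n_r\to\infty$, the Choi state of $\mathcal E$ is $j$-extendible for every $j$. By (d), $\mathcal E$ is measure-and-prepare.

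Put $\kappa=\min\{\log M,I(A;B^n)\}$. Define $\rho^{(0)}=\rho_{AB^n}$ and $\rho^{(r+1)}=\mathcal G_r(\rho^{(r)})$. The state $\rho^{(r)}$ is invariant under permutations of the $B_i$ and has marginal $\sigma^{(r)}$. Let $\omega_r$ be its $AB_1$ marginal, and let $f_r(t)$ be the value of $I(A;B^t)$ in this state.

All outputs of all five blocks have the same joint state with $A$. Therefore
$$\omega_{r+1}=\frac1{m_r+1}\sum_{t=0}^{m_r}\Phi_{t,1}\big(\rho^{(r)}_{AB^t}\big),$$
where the channels are those of $\sigma^{(r)}$. Convexity and (4.5) yield the telescoping bound
$$(4.6)\qquad h^2(\omega_r,\omega_{r+1}^\Gamma)\le\frac1{m_r+1}\sum_{t=0}^{m_r}\big(f_r(t+1)-f_r(t)\big)=\frac{f_r(m_r+1)}{m_r+1}.$$

By (a), $f_r(m_r+1)\le f_0(n)=I(A;B^n)$. If $n_r\ge2$, then $2(m_r+1)\le n_r$, and (b) applied to two disjoint groups of $m_r+1$ systems gives $f_r(m_r+1)\le\log M$. If $n_r=1$, the right side of (4.6) is at most $2\log M$. In all cases, (3.3) gives
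$$h^2(\omega_r,\omega_{r+1}^\Gamma)\le\frac{5\kappa}{n_r}\le\frac{5\kappa}{4^rn}.$$
The same bound holds for $h^2(\omega_r^\Gamma,\omega_{r+1})$. The triangle inequality along $\omega_0,\omega_1^\Gamma,\omega_2,\omega_3^\Gamma,\dots$ now shows that, for every even $r$,
$$h(\omega_0,\omega_r)\le\sum_{s\ge0}2^{-s}\sqrt{\frac{5\kappa}n}=\sqrt{\frac{20\kappa}n}.$$
Since $\omega_0=\rho_{AB}$ and $\omega_r=\mathcal E_r(\rho_{AB^n})$, the theorem follows by lower semicontinuity. □

PROOF OF THEOREM 4.2. Let $\sigma'=\mathcal G_0(\sigma)$. We first show that
$$(4.10)\qquad h\big(\sigma_k,(\sigma'_k)^\top\big)\le10k\sqrt{(\log d)/n}.$$
If $k>m$, then $k>n/5$ and the right side exceeds $\sqrt2$. We may thus assume that $k\le m$.

The random permutation in $\mathcal G_0$ assigns the $k$ parties to distinct outputs of the five blocks. By convexity, it suffices to prove the bound for a fixed assignment. Call the parties assigned to block $i$ *group $i$*, and let $k_i$ be their number.

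For $i=0,\dots,5$, define a $k$-party state $\eta_i$ as follows. Apply $\Phi$ to the first $i$ blocks of $\sigma$, and give groups $1,\dots,i$ their outputs. Give the other parties distinct original systems outside these blocks. There are enough such systems because $k\le m$, and their choice is immaterial by symmetry. Then $\eta_0=\sigma_k$, and $\eta_5$ is the state produced under the fixed assignment.

Fix $i\in\{1,\dots,5\}$, put $j=k_i$, and let $\Gamma$ transpose the systems of group $i$. If $j=0$, then $\eta_i^\Gamma=\eta_{i-1}$. The same holds if $j=k$, since $\Phi_{t,k}(\sigma_t)=\sigma_k^\top$ by (3.2).

Suppose that $0<j<k$. Let $A$ consist of the outputs held by the groups before $i$ and the original systems held by the groups after $i$. Choose the latter, if there are any, in block $5$. Then $\dim A=d^{k-j}$. The joint state $\rho_{AB^m}$ of $A$ and block $i$ is invariant under permutations of the block and has marginal $\sigma_m$. Moreover,
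$$\eta_{i-1}=\rho_{AB^j},\qquad \eta_i=\frac1{m+1}\sum_{t=0}^m\Phi_{t,j}(\rho_{AB^t}).$$
A $k$-party protocol is in particular a two-party protocol between $A$ and group $i$. For $t\le m-j$ we may therefore use (4.5). For the other $j$ values of $t$ we use $h^2\le2$.

By (a) and (b), $I(A;B^t)$ is nondecreasing in $t$ and at most $2(k-j)\log d$. Each of its unit increments is counted at most $j$ times when (4.5) is summed over $t$. Hence
$$h^2(\eta_{i-1},\eta_i^\Gamma)\le\frac{2j(k-j)\log d+2j}{m+1}\le\frac{25\,j(k-j)\log d}{n},$$
where we used $2\le3(k-j)\log d$ and (3.3).

Now transpose groups $1,\dots,i$ in each $\eta_i$. The invariance of $h$, the triangle inequality and the Cauchy–Schwarz inequality give
$$h(\eta_0,\eta_5^\top)\le5\sqrt{\frac{\log d}n}\sum_{i=1}^5\sqrt{k_i(k-k_i)}\le5\sqrt{\frac{\log d}n}\,\sqrt{k\cdot4k}.$$
This proves (4.10).

Apply (4.10) to each $\sigma^{(r)}$ and sum the geometric series as in the preceding proof. For every even $r$ we obtain
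$$h(\sigma_k,\sigma_k^{(r)})\le20k\sqrt{(\log d)/n}.$$
By a diagonal argument, there is a subsequence of even $r$ along which $\sigma_j^{(r)}$ converges for every $j\ge1$. The limits are consistent and permutation invariant, so by (e) they equal $\int\xi^{\otimes j}\mu(d\xi)$. Lower semicontinuity completes the proof. □

REMARK. The telescoping of mutual information in (4.6) is also used in [4, 5]. The argument of [5] applies Bob's measurement to the spare copies. This is unavailable when his measurement depends on Alice's replies, and Lemma 4.1 takes its place. Inequality (4.3) is modeled on the monotonicity of conditional mutual information under LOCC [9], except that the marginals of $\rho_v$ are replaced by $\alpha_v$ and $\beta_v$. The use of (c) at the leaves follows the proof of strong subadditivity [21]; see also [3].

**5. Examples.** We apply the theorems to four problems. An operator $0\le R\le I$ is called an *LOCC test* if $\operatorname{tr}(R\rho)$ is the probability that a given protocol ends in a given set of leaves, or if $R$ is a limit of such operators. For such a test, $|\operatorname{tr}R(\rho-\omega)|\le V(\rho,\omega)\le h(\rho,\omega)$.

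5.1. *Applications of Theorem 4.1.*

1. *Optimization over separable states.* Let $\dim B=d$ and $s(R)=\max_{\omega\in\mathcal S}\operatorname{tr}(R\omega)$. Denote by $\lambda_n(R)$ the largest eigenvalue of $n^{-1}\sum_{i=1}^nR_{AB_i}$. Symmetrization shows that $\lambda_n(R)$ is the maximum of $\operatorname{tr}(R\rho)$ over $n$-extendible states. Since separable states are $n$-extendible, Theorem 4.1 gives the following result.

COROLLARY 5.1. *For every LOCC test $R$,*
$$s(R)\le\lambda_n(R)\le s(R)+\sqrt{20(\log M)/n}.$$
*Consequently, for $0<\varepsilon<1$, the value $s(R)$ can be computed to additive error $\varepsilon$ in $\exp(O(\varepsilon^{-2}\log M\log d))$ arithmetic operations.*

This is the running time obtained in [4, 5] for one-way tests. Similarly, if $n>20\varepsilon^{-2}\log M$, the semidefinite program of [10] for $n$-extendibility accepts all separable states and rejects all states at $V$-distance at least $\varepsilon$ from $\mathcal S$.

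2. *Squashed entanglement.* The squashed entanglement of $\rho_{AB}$ is half the infimum of $I(A;B|C)$ over its extensions [9]. Put $\delta=\min_{\omega\in\mathcal S}V(\rho_{AB},\omega)$.

COROLLARY 5.2. *Every extension $\rho_{ABC}$ satisfies*
$$I(A;B|C)\ge\frac{\delta^6}{(164\log M)^2}.$$

PROOF. We follow the reduction of [19]. Write $J=I(A;B|C)$ and assume that $\delta>0$. By the theorem of Fawzi and Renner [11], there is a channel $\mathcal R$ from $C$ to $BC$ with
$$\tfrac12\|\rho_{ABC}-\mathcal R(\rho_{AC})\|_1\le\sqrt J.$$
Apply $\mathcal R$ to $C$ successively $n$ times, keeping the outputs $B_1,\dots,B_n$. By the triangle inequality and contractivity, the $AB_i$ marginal is within trace distance $i\sqrt J$ of $\rho_{AB}$. Symmetrizing and using Theorem 4.1, we get
$$\delta\le n\sqrt J+\sqrt{20(\log M)/n}.$$
Take $n=\lceil80\delta^{-2}\log M\rceil\le82\delta^{-2}\log M$. Then $\sqrt J\ge\delta/(2n)$, which is the claim. □

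For one-way protocols, [4] proves a lower bound that is quadratic in the distance and has no dimensional factor. We do not obtain that stronger inequality for unrestricted protocols.

3. *Simultaneous messages and fingerprinting.* Theorem 4.1 allows interaction to be exchanged for additional copies of Bob's state.

COROLLARY 5.3. *For every LOCC test $R$ and every $n\ge1$ there is a measure-and-prepare channel $\mathcal E$ from $B^n$ to $B$ such that, for all states $\alpha$ on $A$ and $\beta$ on $B$,*
$$\big|\operatorname{tr}R\big(\alpha\otimes[\beta-\mathcal E(\beta^{\otimes n})]\big)\big|\le2\sqrt{20\log(2M)/n}.$$

PROOF. Measure-and-prepare channels form a compact convex set, and the expression inside the absolute value is affine in $\mathcal E$. By the minimax theorem, it suffices to show the following. For every finitely supported distribution of $(s,\alpha,\beta)$ with $s=\pm1$, some $\mathcal E$ makes the mean of $s\operatorname{tr}R(\alpha\otimes[\beta-\mathcal E(\beta^{\otimes n})])$ at most the stated bound.

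Apply Theorem 4.1 to the mean of $|s\rangle\langle s|\otimes\alpha\otimes\beta^{\otimes n}$, giving the sign register to Alice. Her system now has dimension $2M$. She can read $s$ before the test is run, and $s$ times the indicator of acceptance lies in $[-1,1]$. Its expectation therefore changes by at most $2h$. □

Suppose that two players, with no shared randomness or entanglement, each send $q$ qubits to a referee. The referee applies an LOCC test to the two messages and errs with probability at most $1/3$. Use Corollary 5.3 on each side in turn, with $n=O(q)$ chosen so that each use adds at most $1/20$ to the error. Each player can then send a measurement outcome, from which the referee prepares the corresponding state.

By Carathéodory's theorem applied to the Choi state, $2^{2(n+1)q}$ outcomes suffice. After a constant number of repetitions, we have a classical private-coin protocol with $O(q^2)$ bits and error at most $1/3$.

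For equality of $N$-bit strings, such classical protocols need $\Omega(\sqrt N)$ bits [23]. Hence every LOCC referee needs $q=\Omega(N^{1/4})$, whereas a joint measurement allows $q=O(\log N)$ [6]. Hasegawa, Le Gall and Modanese [12] asked whether the exponential saving survives under LOCC, and treated one-way and restricted two-way referees. The bound above rules it out for all LOCC referees.

5.2. *Application of Theorem 4.2.*

4. *Unentangled proofs.* Consider a polynomial-time quantum verifier that receives $k$ proofs of $q$ qubits each and whose acceptance operator is a $k$-party LOCC test. On positive instances, some product of proofs is accepted with probability at least $c$. On negative instances, every product is accepted with probability at most $s$. Here $c$ and $s$ are efficiently computable, and $k$, $q$ and $1/(c-s)$ are polynomially bounded. Denote the resulting class of promise problems by $\mathrm{QMA}_{\mathrm{LOCC}}(k)$. The power of verifiers restricted to unentangled measurements was raised in [1], and the one-way case was settled in [4, 17].

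COROLLARY 5.4. *For every polynomially bounded $k\ge2$, we have $\mathrm{QMA}_{\mathrm{LOCC}}(k)=\mathrm{QMA}$.*

PROOF. A verifier may ignore all proofs but one, so $\mathrm{QMA}\subseteq\mathrm{QMA}_{\mathrm{LOCC}}(k)$.

Conversely, ask a single prover for $n=\lceil1600k^3q/(c-s)^2\rceil$ registers, each intended to contain all $k$ proofs. Select $k$ distinct registers in random order, take the $i$th proof from the $i$th selected register, and run the original verifier. On positive instances, an honest prover is accepted with probability at least $c$.

On negative instances, the selected registers are in the state $\sigma_k$, where $\sigma$ is the symmetrization of the prover's message. Any state $\xi^{\otimes k}$ supplies a product of proofs and is accepted with probability at most $s$. Theorem 4.2 with $d=2^{kq}$ bounds the acceptance probability by
$$s+20k\sqrt{kq/n}\le\frac{c+s}2.$$
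The gap is inverse polynomial, so standard error reduction for QMA applies. □

**6. Proofs of Propositions 2.1 and 2.2.**

PROOF OF PROPOSITION 2.1. Let $N=2^L$ with $L\ge1$, and let $G_1,\dots,G_N$ be pairwise anticommuting Hermitian unitaries on $\mathbb C^D$. For a real unit vector $x$ we have $(\sum_jx_jG_j)^2=I$. Hence $\sum_j(\operatorname{tr}FG_j)^2\le(\operatorname{tr}F)^2$ for $F\ge0$, and every measurement $(F_y)$ satisfies
$$(6.1)\qquad \frac1N\sum_{j=1}^N\sum_y\frac{|\operatorname{tr}F_yG_j|}{D}\le N^{-1/2}.$$

Choose $j,i_1,\dots,i_L$ independently and uniformly in $\{1,\dots,N\}$, and encode $j$ by signs $e_1,\dots,e_L$. For $s=\pm1$, give Alice the classical values $i_1,\dots,i_L$ and the state $(I+sG_j)/D$. Give Bob the state $\bigotimes_{l=1}^L(I+e_lG_{i_l})/D$. Let $\rho_s$ be the resulting average state.

Two messages reveal $s$. Alice announces the $i_l$. Bob measures the $G_{i_l}$ and announces $j$. Alice then measures $G_j$.

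For one-way protocols we use the following consequence of (6.1). Suppose that a party holds a register $(I\pm G_i)/D$, where $i$ is uniform and independent of everything else available to that party. Replacing this register by $I/D$ changes the joint law of the party's outcome and all the classical variables by at most $N^{-1/2}/2$ in total variation.

If Alice measures first, replace her quantum register. If Bob measures first, replace his $L$ registers one at a time. His outcome is then independent of all the classical variables, so Alice's register can be replaced as well. In both cases the final law does not depend on $s$. The two original laws are therefore within $(L+1)2^{-L/2}$ of each other, which tends to zero. □

PROOF OF PROPOSITION 2.2. Let $L=\min\{n,\lfloor\log_2M\rfloor\}$ and $p=L/n$. Identify a subspace of $A$ with $L$ qubits, and let $B$ consist of a flag in $\{0,\dots,L\}$ and one qubit. For $i\le L$, give $B_i$ the flag $i$ and put its qubit in a singlet with the $i$th qubit of $A$. Give the other systems the flag $0$ and a fixed qubit state. Permuting the $B_i$ at random yields an $n$-extendible state $\rho_{AB}$.

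Consider the following protocol. Bob announces his flag $i$, and the protocol stops if $i=0$. Otherwise, both parties measure the same uniformly chosen Pauli observable, Alice on her $i$th qubit, and report "equal" or "different". Alice first checks that her system lies in the chosen subspace, and the report is "equal" if it does not.

Under $\rho_{AB}$, the report "different" has probability $p$ and "equal" has probability $0$. Two qubits in a product state with Bloch vectors $a$ and $b$ give equal outcomes with probability $(1+a\cdot b/3)/2\ge1/3$. Thus, if a separable state $\omega$ gives "different" with probability $x^2$, $x\ge0$, it gives "equal" with probability at least $x^2/2$. Therefore
$$h^2(\rho_{AB},\omega)\ge(\sqrt p-x)^2+\frac{x^2}2\ge\frac p3.\qquad\square$$
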